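\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb,esint}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ran}{ran}

\begin{document}
\title{Asymptotic analysis on thin domains:\\ all limits of reflected Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the processes that arise as limits of stationary reflected Brownian motions in smooth domains of $\R^d$ which converge to a compact set and whose volume tends to zero. Nothing is assumed about the shape of the domains. For $d\ge3$, a continuous process is such a limit if and only if it is a function of a reversible Markov process and its diffusion matrix $a$, defined through the quadratic variation, satisfies $0\le a\le\Id$ and $\tr a\le d-1$. The limit can be approximated by Brownian motions on graphs if and only if $\tr a\le1$. In the plane every limit can be approximated in this way, and the two inequalities still characterize the limits among symmetric diffusions, but for general processes there is a topological obstruction. As an application, we identify the diffusions on a given graph that come from thin domains, and we realize gluing conditions with memory.
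\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Dendrites, pore networks and foams confine a diffusing particle to a region that fills very little of the surrounding space. The usual way to study such a particle is to replace the region by a graph, and the motion by a one dimensional diffusion with gluing conditions at the vertices. The theorems that justify this step begin with a particular family of domains and compute its limit. They leave open which limits are possible at all, and when a graph is an adequate model. This paper addresses both questions for a particle in equilibrium.

For a bounded, connected, smooth domain $G\subset\R^d$, let $Z^G$ be the stationary reflected Brownian motion
\begin{equation}\label{rbm}
 dZ^G_t=\sqrt2\,dB_t+\nu(Z^G_t)\,d\phi_t,\qquad Z^G_0\text{ uniformly distributed in }G,
\end{equation}
where $\nu$ is the inward normal and $\phi$ is the boundary local time. Let $K\subset\R^d$ be compact and connected. We call a process a \emph{thin domain limit on $K$} if it is the weak limit of $Z^{G_n}$ for some domains with $|G_n|\to0$ and $\overline{G_n}\to K$ in the Hausdorff metric. When $K$ is a graph, or any other null set, the condition on the volume is automatic.

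The classical example is a union of cylinders around the edges $I_l$ of a graph and balls around its vertices $O_j$. Freidlin and Wentzell \cite{FW} showed that, when the radii are comparable, the limit is a Brownian motion on the graph with Kirchhoff conditions. Freidlin \cite{Fr} conjectured that larger balls lead to the conditions
\begin{equation}\label{glue}
 \sum_{l:I_l\sim O_j}p_{j,l}\,\partial_lf(O_j)=\alpha_j\bar Lf(O_j),
\end{equation}
where $\bar L$ is the generator and $\partial_l$ is the outgoing derivative along $I_l$. Hsu \cite{Hsu} proved this conjecture for $d=2,3$. Other geometries and time scales are treated in \cite{AK,CINP,Hsu2,Sp}, the spectral problem in \cite{EP,KZ}, and convergence within the class of graph diffusions in \cite{KT}. Section 9 of \cite{Hsu} asks about other ways of thickening the graph, and points out that the edges are the difficult part, since separation of variables is lost.

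Our main result, Theorem \ref{main}, describes all possible outcomes. For $d\ge3$, a continuous process $X$ in $K$ is a thin domain limit if and only if it has the law of $F(Y)$, for some reversible Markov process $Y$ and some function $F$, and its quadratic variation satisfies
\begin{equation}\label{intro qv}
 d\langle X\rangle_t=2a_t\,dt,\qquad 0\le a_t\le\Id,\qquad \tr a_t\le d-1.
\end{equation}
The process $Y$ may be infinite dimensional and may jump, and $X$ itself need not be Markov. Thus a domain shrinking to a segment in $\R^3$ can reproduce a coordinate of a reversible system with any number of degrees of freedom. The trace also decides whether a graph model is adequate. By Theorem \ref{graph thm}, a thin domain limit can be approximated by Brownian motions on graphs exactly when $\tr a_t\le1$. This is always so in the plane, and it can fail in every higher dimension.

The proof of necessity has two steps. We first show that any domain $G$ can be compressed by a diffeomorphism $\Phi$ which moves points by about $|G|^{1/d}$ at most, and for which $\Phi(Z^G)$ satisfies \eqref{intro qv} exactly. We then construct $Y$ by recording, along with the position, all the functions that can be built from the position and the semigroup.

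Sufficiency takes most of the work. Tubes are not enough, since they only give $\tr a\le1$. We describe the state of $Y$ by the position $x$ and by extra coordinates $y$, and we split its Dirichlet form into a part that moves only $y$ and a superposition of Brownian motions on flat pieces of dimension at most $d-1$. Each piece becomes a thin plate in $\R^d$, and the plate that contains the particle determines $y$. Short connectors of negligible volume produce the remaining motion. The plates necessarily cross one another. When $d\ge3$ they can be interlaced along the crossings, so that each one conducts as if the others were absent.

The closest earlier result is the theorem of Camar-Eddine and Seppecher \cite{CS}, which builds on work of Mosco \cite{Mo}. They showed that, for $d\ge3$, the closure of the energies $\int_\Omega\alpha(x)|\nabla u|^2dx$ in the fixed space $L^2(\Omega)$ is the set of Dirichlet forms. There the conductivity is chosen independently of the mass, the limit is Markov in $x$, and its speed is not constrained. In a thin domain one set carries both the mass and the conductivity, which is the source of \eqref{intro qv}. The use of thin connectors to create interactions comes from \cite{CS} and from the homogenized models with several phases and with memory in \cite{MK}. For periodic media, the trace inequality is the low volume form of the Hashin--Shtrikman bound \cite{HS}. It is also a scalar relative of Bouchitt\'e's vanishing mass conjecture \cite{Bo}; see \cite{BIR,GR} for results on that conjecture and \cite{ANV} for a converse. Those papers concern static fields and do not describe the limiting dynamics. Our convergence criterion is a version of the Mosco convergence of Kuwae and Shioya \cite{KS}.

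Section \ref{sec prelim} contains the definitions and the statements. Section \ref{sec apriori} proves the constraints on a limit. Section \ref{sec constr} constructs the domains from four lemmas, which are proved in Section \ref{sec lemmas}. The theorems are deduced in Section \ref{sec conv}. Section \ref{sec rem} explains the role of the equilibrium assumption and lists what remains open. The appendices prove two general facts about reversible processes.

\section{Notation and preliminaries}\label{sec prelim}

\subsection{General notation}
Throughout, $d\ge2$ and $K\subset\R^d$ is compact and connected. We write $|A|$ for Lebesgue measure, $V_d$ for the volume of the unit ball, $A^\delta$ for the open $\delta$-neighborhood of $A$, and $\fint$ for an average. Distances between finite measures are taken in the bounded Lipschitz metric. For an integer $1\le k\le d-1$, let
\[
 \cA_k=\{a\in\R^{d\times d}:\ a=a^T,\ 0\le a\le\Id,\ \tr a\le k\}.
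\]
Every $a\in\cA_k$ is a convex combination, measurable in $a$, of orthogonal projections of rank at most $k$. To see this, diagonalize $a$ and note that the vertices of $\{t\in[0,1]^d:\sum t_i\le k\}$ have entries $0$ and $1$.

A process $X$ in $\R^d$ \emph{has a quadratic variation} if, for each $t>0$, the limit
\[
 \langle X\rangle_t=\lim_{n\to\infty}\sum_{i=0}^{n-1}\big(X_{(i+1)t/n}-X_{it/n}\big)^{\otimes2}
\]
exists in $L^1$. Weak convergence of processes refers to $C([0,\infty);\R^d)$.

\subsection{Reversible Markov processes}
A \emph{reversible Markov process} is a stationary Markov process $Y$ on a standard Borel space $E$, with one dimensional law $\mu$, whose transition operators $P_t$ form a strongly continuous self-adjoint semigroup on $L^2(\mu)$. We require no regularity of its paths. By Kolmogorov's theorem, every such semigroup that preserves positivity and constants comes from a process. The Dirichlet form is
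\[
 \cE(u)=\sup_{t>0}\frac{\E(u(Y_t)-u(Y_0))^2}{2t}=\lim_{t\to0}\frac{\E(u(Y_t)-u(Y_0))^2}{2t}.
\]
Its domain $\cF=\{u\in L^2(\mu):\cE(u)<\infty\}$ is a separable Hilbert space in which the bounded functions are dense. It contains every Lipschitz function of finitely many of its elements; see \cite[Chapter 1]{FOT}. For $f\in L^2(\mu)$ and $\lambda>0$, set
\begin{equation}\label{W}
 W(f,\lambda)=\inf_{u\in\cF}\Big\{\cE(u)+\lambda\int(u-f)^2d\mu\Big\}.
\end{equation}
The next two lemmas are proved in the appendices.

\begin{Lemma}\label{lem qv}
If $F\in\cF^d$, then $X=F(Y)$ has a quadratic variation, and
\[
 \E\,\big|\E\big[(X_h-X_0)^{\otimes2}-\langle X\rangle_h\,\big|\,Y_0\big]\big|=o(h)\qquad\text{as }h\to0.
\]
\end{Lemma}

\begin{Lemma}\label{lem crit}
Let $Y$ and $Y^n$ be reversible Markov processes on $E$ and $E_n$, where $E$ is compact metric, and let $\pi_n:E_n\to E$ be Borel. Suppose that $\pi_n(Y^n_0)$ converges in law to $Y_0$, and that $W_n(f\circ\pi_n,\lambda)\to W(f,\lambda)$ for all rational $\lambda>0$ and all $f$ in a dense subset of the unit ball of $C(E)$. Then the finite dimensional distributions of $\pi_n(Y^n)$ converge to those of $Y$.
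\end{Lemma}

\subsection{Symmetric diffusions and graphs}
Let $\mu$ be a compactly supported probability measure on $\R^d$, and let $a$ be a bounded Borel field of nonnegative symmetric matrices. Suppose that $\int\nabla u\cdot a\nabla u\,d\mu$, $u\in C^\infty(\R^d)$, defines a closable form on $L^2(\mu)$. Its closure is a regular, strongly local Dirichlet form on the support of $\mu$. We call the associated stationary process the \emph{$(\mu,a)$-diffusion}.

The process $Z^G$ is an example, with $a=\Id$. For a second example, take a finite connected graph embedded in $\R^d$ with straight edges. Let $\mu$ have a positive constant density on each edge, and let $a$ be the projection onto the direction of the edge. We call the result a \emph{Brownian motion on a weighted graph}. It satisfies \eqref{glue} with $\alpha_j=0$, and it is the limit found in \cite{FW}.

We use two facts about a $(\mu,a)$-diffusion $X$; see \cite[Sections 5.2 and 5.7]{FOT}. First,
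\begin{equation}\label{qv diff}
 \langle X\rangle_t=2\int_0^ta(X_s)\,ds.
\end{equation}
Second, for smooth $f$ and fixed $t$, the Lyons--Zheng decomposition \cite{LZ} gives
\begin{equation}\label{LZ}
 f(X_s)-f(X_0)=\tfrac12M_s-\tfrac12(\hat M_t-\hat M_{t-s}),\qquad 0\le s\le t.
\end{equation}
Here $M$ is a continuous martingale for the filtration of $X$, with $M_0=0$ and $\langle M\rangle_s=2\int_0^s(\nabla f\cdot a\nabla f)(X_r)\,dr$, and $\hat M$ has the same properties for the reversed process $(X_{t-s})_{s\le t}$. If $a\le\Id$, the Burkholder--Davis--Gundy inequality yields
\begin{equation}\label{fourth}
 \E|X_t-X_0|^4\le C_d\,t^2.
\end{equation}
Hence any family of such diffusions supported in a fixed ball is tight.

\subsection{Diffusion processes on thin domains}
Thin domain limits were defined after \eqref{rbm}. A \emph{graph limit on $K$} is a weak limit of Brownian motions on weighted graphs $\Gamma_n\subset K^{1/n}$. For a continuous process $X$ with values in $K$, consider the following conditions.
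\begin{itemize}
\item[(R)] There are a reversible Markov process $Y$ and a Borel map $F$ such that $X$ and $F(Y)$ have the same finite dimensional distributions.
\item[(Q$_k$)] $X$ has a quadratic variation, and $\langle X\rangle_t\in2t\cA_k$ almost surely for each $t>0$.
\end{itemize}
For a stationary process, (Q$_{d-1}$) is the integrated form of \eqref{intro qv}.

\begin{Theorem}\label{main}
Let $d\ge3$. A continuous process with values in $K$ is a thin domain limit on $K$ if and only if it satisfies \emph{(R)} and \emph{(Q$_{d-1}$)}.
\end{Theorem}

\begin{Theorem}\label{graph thm}
\begin{enumerate}
\item[(i)] If $d\ge3$, a continuous process with values in $K$ is a graph limit on $K$ if and only if it satisfies \emph{(R)} and \emph{(Q$_1$)}.
\item[(ii)] If $d=2$, the thin domain limits on $K$ are exactly the graph limits on $K$. They satisfy \emph{(R)} and \emph{(Q$_1$)}, but these conditions are not sufficient in general.
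\end{enumerate}
\end{Theorem}

For symmetric diffusions the criterion is the same in all dimensions.

\begin{Theorem}\label{diff thm}
Let $d\ge2$. A $(\mu,a)$-diffusion with values in $K$ is a thin domain limit on $K$ if and only if $a\in\cA_{d-1}$ holds $\mu$-almost everywhere.
\end{Theorem}

For example, the reflected diffusion with generator $c\Delta$ in a ball is a thin domain limit exactly when $c\le(d-1)/d$, and a graph limit exactly when $c\le1/d$. As another example, let $Y$ have generator $\Delta$ on a closed Riemannian manifold of any dimension, and let $F$ be a smooth real function with $|\nabla F|\le1$. Then $F(Y)$ is a thin domain limit on a segment in $\R^3$. For gluing conditions we obtain the following.

\begin{Corollary}\label{cor}
Let $\Gamma\subset\R^d$ be a finite connected graph with straight edges.
\begin{enumerate}
\item[(i)] Consider the stationary diffusion on $\Gamma$ with $\bar Lf=a_lf''+b_lf'$ on $I_l$ and with the conditions \eqref{glue}. Assume that $a_l>0$ and $b_l$ are smooth on the closed edges, $p_{j,l}>0$ and $\alpha_j\ge0$. It is a thin domain limit on $\Gamma$ if and only if it is reversible and $a_l\le1$ for all $l$.
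\item[(ii)] Let $d\ge3$. Given $s_l>0$, put $w_j=\sum_{l:I_l\sim O_j}s_l$ and $p_{j,l}=s_l/w_j$. Let $\alpha_j\ge0$, and let $\varkappa_j$ be measures on $(0,\infty)$ with $\int r^{-1}\varkappa_j(dr)<\infty$. There is a thin domain limit $X$ on $\Gamma$ with the following property. For $f\in C(\Gamma)$ and $\lambda>0$, the function $\int_0^\infty e^{-\lambda t}\E[f(X_t)|X_0=x]\,dt$ agrees almost everywhere on the open edges with a function $u\in C(\Gamma)$ that satisfies $\lambda u-u''=f$ and
\begin{equation}\label{memory}
 \sum_{l:I_l\sim O_j}p_{j,l}\,\partial_lu(O_j)=\Big(\alpha_j+\int\frac{\varkappa_j(dr)}{\lambda+r}\Big)u''(O_j).
\end{equation}
\end{enumerate}
\end{Corollary}

In \eqref{memory} the delay coefficient of \eqref{glue} depends on the frequency $\lambda$, which means that the vertex has memory. For related processes see \cite{BD,CINP}.

\section{A priori constraints}\label{sec apriori}
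The necessity of (R) and (Q$_{d-1}$) comes from the following two propositions.

\begin{Proposition}\label{prop compress}
Let $G\subset\R^d$ be a bounded smooth domain and let $R>(|G|/V_d)^{1/d}$. There is a smooth diffeomorphism $\Phi$ of $\R^d$ such that
\[
 |\Phi(x)-x|\le R\quad\text{and}\quad\nabla\Phi(x)\in\cA_{d-1}\qquad\text{for all }x\in\overline G.
\]
Consequently, $\Phi(Z^G)$ is a $(\mu,a)$-diffusion with $a=(\nabla\Phi)^2\circ\Phi^{-1}\in\cA_{d-1}$, and it stays within distance $R$ of $Z^G$ at all times.
\end{Proposition}

\begin{Proposition}\label{prop closed}
Let $X^n$ be $(\mu_n,a_n)$-diffusions supported in a fixed ball, with $a_n\in\cA_k$. If $X^n$ converges weakly to $X$, then $X$ satisfies \emph{(R)} and \emph{(Q$_k$)}.
\end{Proposition}

Lipschitz maps that compress small sets are a familiar theme in geometric measure theory; see \cite{ACP} for the plane and \cite{DM,Ga} for recent work on related questions in higher dimensions. We prove the version we need by combining Alexandrov's estimate for the gradient image with the regularity of convex envelopes, for which see \cite{GrR}.

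\subsection{Proof of Proposition \ref{prop compress}}
Choose a bounded open set $U\supset\overline G$ with $R_0:=(|\overline U|/V_d)^{1/d}<R$. Let $\delta\in(0,1)$ and $q(x)=\delta|x|^2/2$. Let $\mathcal S$ be the set of convex functions $v\le q$ on $\R^d$ such that $v-|x|^2/(2d)$ is subharmonic in $U$.

This set contains a function bounded below by $q-C$. Indeed, take a convex function $\psi\le q$ of linear growth that differs from $|x|^2/2$ by a constant on $U$, and use $\max(\psi,q-C)$ with $C$ large. Let $v$ be the supremum of $\mathcal S$. It is convex, hence continuous, and it inherits the mean value inequality. Thus $v\in\mathcal S$.

\emph{Step 1: $v\in C^{1,1}$ and $0\le\nabla^2v\le\Id$.}
Let $u=|x|^2/2-v$, let $\hat u$ be the convex envelope of $u$, and set $\tilde v=|x|^2/2-\hat u$. Since $(1-\delta)|x|^2/2\le\hat u\le u$, we have $v\le\tilde v\le q$. As $u$ is superlinear, each $x$ is a convex combination $\sum t_ix_i$ with $\hat u(x)=\sum t_iu(x_i)$, and $\hat u$ is affine on the convex hull of the $x_i$. The convexity of $v$ gives
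\[
 \hat u(x+h)+\hat u(x-h)\le\sum t_i\big(u(x_i+h)+u(x_i-h)\big)\le2\hat u(x)+|h|^2.
\]
Hence $\tilde v$ and $|x|^2/2-\tilde v$ are both convex, so $\tilde v\in C^{1,1}$ and $0\le\nabla^2\tilde v\le\Id$.

Let $x\in U$ be a point where $\tilde v$ is twice differentiable. If $\tilde v(x)>v(x)$, then $\hat u$ is affine on an open segment through $x$, so $\nabla^2\tilde v(x)$ has the eigenvalue $1$. If $\tilde v(x)=v(x)$, then for small $r$,
\[
 \fint_{\partial B(x,r)}\tilde v\ge\fint_{\partial B(x,r)}v\ge\tilde v(x)+\frac{r^2}{2d}.
\]
In both cases $\Delta\tilde v(x)\ge1$. Therefore $\tilde v\in\mathcal S$, and so $\tilde v=v$.

\emph{Step 2: $|\nabla v(\{v<q\})|\le|\overline U|$.}
Suppose that $\nabla^2v(x)$ exists and is positive definite at some $x\in\{v<q\}\setminus\overline U$, and let $\ell$ be the tangent affine function at $x$. By convexity, the sets $\{v<\ell+\varepsilon\}$ shrink to $x$ as $\varepsilon\to0$. Hence $\max(v,\ell+\varepsilon)\in\mathcal S$ for small $\varepsilon$, contrary to the maximality of $v$. It follows that $\det\nabla^2v\le\mathbf 1_{\overline U}$ almost everywhere on $\{v<q\}$, and the area formula gives the claim.

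\emph{Step 3: $|\nabla v(x)-\delta x|\le R_0$ for all $x$.}
The function $w=q-v$ is nonnegative and satisfies $\nabla^2w\le\delta\,\Id$. Thus, for every $x$ and every zero $y$ of $w$,
\[
 \frac{|\nabla w(x)|^2}{2\delta}\le w(x)\le\frac\delta2|x-y|^2,\qquad\nabla v(y)=\delta y.
\]
So $|\nabla v(y)-\delta x|\ge|\nabla w(x)|$ whenever $v(y)=q(y)$. The map $\nabla v$ is onto, because $v\ge q-C$. Therefore the open ball with center $\delta x$ and radius $|\nabla w(x)|$ lies in $\nabla v(\{v<q\})$, and Step 2 applies.

Now mollify $v$ with an even kernel of small support. The bounds of Steps 1 and 3 persist, and $\Delta v\ge1$ on $\overline G$. Put
\[
 \Phi(x)=\frac{(1+\delta)x-\nabla v(x)}{1+d\delta}.
\]
This is the gradient of a smooth uniformly convex function, hence a diffeomorphism. We have $0<\nabla\Phi\le\Id$, and $\tr\nabla\Phi\le(d-1+d\delta)/(1+d\delta)\le d-1$ on $\overline G$. Finally, $|\Phi(x)-x|\le R_0+O(\delta)$ on $\overline G$, which is less than $R$ for small $\delta$. \qed

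\subsection{Proof of Proposition \ref{prop closed}}
\emph{Condition} (R). Consider the countable set of formal expressions built from the symbols $1,x_1,\dots,x_d$ by rational linear combinations, products, and operations $\mathsf P_t$ with $t\ge0$ rational. If $\mathsf P_t$ is read as the semigroup $P^n_t$ of $X^n$, an expression $w$ gives a Borel function $w_n$ on the support of $\mu_n$. By induction on the length of $w$, there is a constant $c_w$ with $|w_n|\le c_w$ and $\cE_n(w_n)\le c_w^2$ for all $n$.

Let $\pi_n=(w_n)_w$, a map into $\prod_w[-c_w,c_w]$, and let $E$ be the closure of the union of the ranges. The coordinate functions $\hat w$ form an algebra over $\mathbb Q$, which is dense in $C(E)$ by the Stone--Weierstrass theorem. Along a subsequence, the images of $\mu_n$ converge to a probability measure $\mu$ on $E$, and then
\begin{equation}\label{inner}
 \int\hat v\hat w\,d\mu=\lim_n\int v_nw_n\,d\mu_n\qquad\text{for all expressions }v,w.
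\end{equation}
Define $P_t\hat w=\widehat{\mathsf P_tw}$. By \eqref{inner}, this is well defined and extends to a semigroup of self-adjoint contractions of $L^2(\mu)$ with $P_t1=1$. It preserves positivity, because $\int\hat v^2P_t(\hat w^2)\,d\mu\ge0$. The spectral theorem gives $\|P^n_tw_n-w_n\|^2\le tc_w^2$, and this bound also passes to the limit. Hence $P_t$ extends to a strongly continuous semigroup indexed by real $t$. Let $Y$ be the corresponding process.

For rational times $0=t_0<\dots<t_r$, the expectation of $\prod_iw^i_n(X^n_{t_i})$ is the integral of the single expression $w^0\mathsf P_{t_1}(w^1\mathsf P_{t_2-t_1}(\cdots))$. So $\pi_n(X^n)$ converges in law to $Y$ at any finite set of rational times. By stochastic continuity, (R) holds with $F=(\hat x_1,\dots,\hat x_d)$.

\emph{Condition} (Q$_k$). We may take $X=F(Y)$. The bound \eqref{fourth} holds for $X$, so $F\in\cF^d$, and $\langle X\rangle$ exists by Lemma \ref{lem qv}. Let $(H,c)$ be either $(\Id,k)$ or $(e\otimes e,1)$ with $|e|=1$, and put $V_t=\tr(H\langle X\rangle_t)$. We must show that $V_t\le2ct$.

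Apply \eqref{LZ} to the components of $Hx$. We get $|H(X^n_t-X^n_0)|^2\le\frac12|M_t|^2+\frac12|\hat M_t|^2$, where $\E[|M_t|^2\,|\,X^n_0]\le2ct$ and $\E[|\hat M_t|^2\,|\,X^n_t]\le2ct$. Passing to the limit, we obtain
\[
 \E\big[g(Y_0)g(Y_t)\,|H(X_t-X_0)|^2\big]\le2ct\int g\,d\mu
\]
for rational $t$ and continuous $g:E\to[0,1]$. By approximation, this holds for all $t$ and for $g=\mathbf 1_A$. Since $\mathbb P(Y_0\in A,Y_t\notin A)\to0$ as $t\to0$, the bound \eqref{fourth} allows us to drop the factor $g(Y_t)$ at a cost $o(t)$.

The functions $e_h(y)=h^{-1}\E[|H(X_h-X_0)|^2\,|\,Y_0=y]$ are bounded in $L^2(\mu)$, and we have just shown that every weak limit point $e_0$ as $h\to0$ satisfies $e_0\le2c$. With $h=t/n$, the operators $h\sum_{i<n}P_{ih}$ converge strongly to $\int_0^tP_s\,ds$. Thus, with a weak limit along a subsequence,
\begin{equation}\label{cond mean}
 \E[V_t|Y_0]=\lim h\sum_{i<n}P_{ih}e_h(Y_0)=\int_0^tP_se_0(Y_0)\,ds\le2ct.
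\end{equation}
Moreover $\E V_h^2\le Ch^2$, by \eqref{fourth}, Minkowski's inequality and Fatou's lemma. Now $V_t$ is the sum of the $n$ time shifts of $V_h$. By \eqref{cond mean}, their conditional expectations given the past add up to at most $2ct$. The remainder is a sum of martingale differences with variance at most $Cnh^2$, which tends to zero. Hence $V_t\le2ct$. \qed

\section{Construction of thin domains}\label{sec constr}
In this section $k\in\{1,d-1\}$ and $N\ge d$. We write $z=(x,y)\in\R^d\times\R^{N-d}$ and $D=K\times[-1,1]^{N-d}$. A vector in $\R^N$ is \emph{vertical} if its $x$-component vanishes. Let $\mathcal B_k$ be the set of $N\times d$ matrices $B=\binom{P}{CP}$, where $C$ is arbitrary and $P$ is an orthogonal projection of $\R^d$ of rank at most $k$. For a unit vector $\omega$, put $\nabla_{s,\omega}u(z)=(u(z+s\omega)-u(z))/s$ if $s>0$, and $\nabla_{0,\omega}u=\omega\cdot\nabla u$.

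\begin{Definition}\label{def adm}
A probability measure $\mu$ on $D$ and a quadratic form $\cE$ on $C^\infty_b(\R^N)$ are a \emph{$k$-admissible pair} if
\begin{equation}\label{adm}
 \cE(u)=\int|B^T\nabla u(z)|^2\,\Lambda(dz,dB)+\int(\nabla_{s,\omega}u(z))^2\,\nu(dz,ds,d\omega).
\end{equation}
Here $\Lambda$ is a measure on $D\times\mathcal B_k$ with first marginal $\mu$ and $\int|B|^2d\Lambda<\infty$, and $\nu$ is a finite measure on the triples with $z\in D$, $z+s\omega\in D$ and $\omega$ vertical.
\end{Definition}

Fix such a pair. Fix also finitely many \emph{tests} $(f,\lambda)$, with $f\in C_b^\infty(\R^N)$, $|f|\le1$ and $\lambda>0$. For each test let
\[
 \cJ(u)=\cE(u)+\lambda\int(u-f)^2d\mu,\qquad W=\inf_{u\in C_b^\infty(\R^N)}\cJ(u).
\]
We omit the test from the notation. Every inequality below is required for all the tests.

\subsection{Models}
A \emph{model} consists of a finite disjoint union $S$ of subsets of $\R^d$, a finite measure $m$ on $S$, a Borel map $\pi:S\to\overline{K^1}\times[-2,2]^{N-d}$, and two numbers $W^-,W^+$ for each test. It is \emph{$\delta$-accurate} if
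\begin{itemize}
\item every piece of $S$ lies in $K^\delta$;
\item the image of $m$ under $\xi\mapsto(\xi,\pi(\xi))$ is within $\delta$ of the image of $\mu$ under $z\mapsto(x,z)$;
\item $W^-\ge W-\delta$ and $W^+\le W+\delta$.
\end{itemize}
The numbers $W^\pm$ are defined through
\[
 \cJ_S(u)=\int_S\big(|\nabla u|^2+\lambda(u-f\circ\pi)^2\big)\,dm.
\]
If $S$ is an open set with a multiple of Lebesgue measure, or a weighted graph, then $W^-=W^+=W(S):=\inf_{H^1(S)}\cJ_S$.

The intermediate models are \emph{networks}. In a network, $S$ is the disjoint union of finitely many \emph{plates} $U_\alpha$. Each plate is a bounded, convex, relatively open subset of a $k$-dimensional affine subspace $H_\alpha\subset\R^d$, and the $H_\alpha$ are distinct. On $U_\alpha$ the measure $m$ has a constant density $\theta_\alpha>0$, and $\pi$ is the restriction of an affine map $\pi_\alpha$ that is constant in the directions normal to $H_\alpha$.

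A \emph{lower competitor} is a function $u=(u_\alpha)$ with $u_\alpha\in H^1(U_\alpha)$ and $|u|\le1$. An \emph{upper competitor} is a family $\phi=(\phi_\alpha)$ of functions in $C^\infty(\R^d)$; in $\cJ_S(\phi)$ we use their full gradients in $\R^d$. Plates interact in one of two ways.

\emph{Networks with links.} A link $(A,A',c)$ consists of two nonempty open subsets of $S$ that meet no common plate, and a number $c>0$. Its length is $\sup_{A\times A'}|\xi-\xi'|$, and its cost is $c$ times the squared length. Here $W^-$ and $W^+$ are the infima, over lower and upper competitors respectively, of
\begin{align*}
 \cJ^-(u)&=\cJ_S(u)+\sum_{\text{links}}c\,\Big(\fint_Au\,dm-\fint_{A'}u\,dm\Big)^2,\\
 \cJ^+(\phi)&=\cJ_S(\phi)+\sum_{\text{links}}c\sup_{A\times A'}(\phi(\xi)-\phi(\xi'))^2.
\end{align*}

\emph{Networks with joints.} Some pairs $\{\alpha,\beta\}$ are declared to be joints. Here $W^-$ is the infimum of $\cJ_S$ over the lower competitors for which $u_\alpha$ and $u_\beta$ have the same trace on $U_\alpha\cap U_\beta$ at every joint. Likewise, $W^+$ is the infimum of $\cJ_S$ over the upper competitors with $\phi_\alpha=\phi_\beta$ near $\overline U_\alpha\cap\overline U_\beta$ at every joint. Two plates that do not form a joint ignore each other, even if they cross.

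\begin{Proposition}\label{prop constr}
Let $\delta>0$.
\begin{enumerate}
\item[(i)] If $d\ge3$ and $k=d-1$, there is a $\delta$-accurate connected smooth domain $G$ with $|G|<\delta$ and $K\subset G^\delta$.
\item[(ii)] If $d\ge3$ and $k=1$, there is a $\delta$-accurate weighted graph.
\item[(iii)] If $N=d=2$, both conclusions hold.
\end{enumerate}
\end{Proposition}

The proof uses four lemmas, whose proofs are postponed to Section \ref{sec lemmas}.

\begin{Lemma}\label{lem links}
For every $\delta>0$ there is a $\delta$-accurate network with links in which all lengths, and the total cost, are at most $\delta$.
\end{Lemma}

\begin{Lemma}\label{lem joints}
For every $\delta>0$ there is a $\delta$-accurate network with joints.
\end{Lemma}

\begin{Lemma}\label{lem plane}
If $N=d=2$, the network in Lemma \ref{lem joints} can be chosen so that the union of the plates is connected and every pair of plates is a joint.
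\end{Lemma}

\begin{Lemma}\label{lem thick}
Let $k=d-1$, and suppose that a network with joints is $\delta$-accurate. If $d\ge3$, or if every pair of plates is a joint, then there are $2\delta$-accurate open sets of arbitrarily small volume.
\end{Lemma}

\subsection{Proof of Proposition \ref{prop constr}}
We begin with the domains. The lemmas give a $\delta/2$-accurate open set $G_0$ with $|G_0|<\delta/2$, which we must make smooth and connected. Let $G'\Subset G_0$ run through an increasing sequence of finite unions of balls that exhausts $G_0$. By weak lower semicontinuity, $W(G')\uparrow W(G_0)$. Fix a large $G'$, and choose $\phi\in C^\infty(G_0)$ with $\cJ_{G_0}(\phi)$ close to $W(G_0)$. On $G'$ it agrees with a function in $C_c^\infty(\R^d)$.

Since $K^\delta$ is open and connected, we can add finitely many polygonal arcs to $\overline{G'}$ and obtain a compact connected subset of $K^\delta$ whose $\delta$-neighborhood contains $K$. By Sard's theorem, it has smooth connected neighborhoods $G\subset K^\delta$ with $|G\setminus G'|$ arbitrarily small. Keep the density of $m$, and let $\pi$ be constant on $G\setminus G'$. Then
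\[
 W(G')\le W(G)\le\cJ_{G_0}(\phi)+O(|G\setminus G'|),
\]
so $G$ can be made $\delta$-accurate.

For the graphs, let $k=1$. If $d=2$, take the union of the closed plates of Lemma \ref{lem plane}. Its value $W(S)$ lies between the numbers $W^-$ and $W^+$ of the network.

If $d\ge3$, glue the closed plates of Lemma \ref{lem joints} at their joints. This gives an abstract metric graph, mapped into $K^\delta$, whose value again lies between $W^-$ and $W^+$. Join its components by polygonal arcs of very small mass, subdivide it so that it is simple, and move the vertices slightly into general position. The result is embedded in $\R^d$. If $m$ and $\pi$ are carried along linearly on each edge, the accuracy changes by an arbitrarily small amount. \qed

\section{Proof of Lemmas \ref{lem links}--\ref{lem thick}}\label{sec lemmas}

\subsection{Proof of Lemma \ref{lem links}}
For each test choose $\varphi\in C_b^\infty(\R^N)$ with $\cJ(\varphi)\le W+\delta/2$. We use two small parameters: first a dyadic number $\sigma$, and then a power $\eta$ of $1/2$. Constants denoted by $C$ are independent of both. The constants implicit in $O(\eta)$ and $O(\sqrt\eta)$ may depend on $\sigma$.

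Let $Q=(-\sigma,\sigma)^N$, and choose $\rho\in C_c^\infty(Q)$ with $0\le\rho\le1+\sigma$ and $\fint_Q\rho=1$. For a measurable function $v$ on $\R^N$ with $|v|\le1$, put
\[
 \tilde v(z)=\fint_Qv(z+w)\rho(w)\,dw.
\]
All the functions $\tilde v$, together with all translates of the functions $\varphi$, form a set $\mathcal C$ that is bounded in $C_b^2(\R^N)$.

\emph{Step 1: a finite form.}
We claim that there is a functional
\[
 \cJ'(u)=\sum_im_i\big(|B_i^T\nabla u(z_i)|^2+\lambda(u-f)^2(z_i)\big)+\sum_{i<j}c_{ij}(u(z_i)-u(z_j))^2
\]
such that
\begin{equation}\label{quad}
 |\cJ'(u)-\cJ(u)|\le\sigma\qquad\text{for all }u\in\mathcal C.
\end{equation}
Here the finitely many points $z_i=(x_i,y_i)$, which need not be distinct, have dyadic coordinates and lie within $\sigma$ of $D$. The $m_i$ are positive, $\sum m_i\delta_{z_i}$ is a probability measure within $\sigma$ of $\mu$, and $B_i\in\mathcal B_k$. The numbers $c_{ij}\ge0$ vanish unless $x_i=x_j$.

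For the first integral in \eqref{adm}, approximate $(z,B)$ in $L^2(\Lambda)$ by a map with finitely many values $(z_i,B_i)$. In the second integral, replace $s$ by $\max(s,\varepsilon)$. This changes the integrand by $O(\varepsilon)$, uniformly on $\mathcal C$. The result is the integral of $(u(z)-u(z'))^2$ against a finite measure on pairs with $x=x'$. Round both points to a fine dyadic grid. Finally, give these new points the matrix $B=0$ and very small masses, and renormalize. This proves the claim.

\emph{Step 2: the network.}
The open cubes of the grid $\eta\mathbb Z^N$ are called cells. For small $\eta$, each of the cubes $Q$ and $Q_i=z_i+Q$ is made up of $M=(2\sigma/\eta)^N$ cells.

By Fubini's theorem, the uniform distribution on $Q_i$ is a mixture of the uniform distributions on the slices $\Sigma=Q_i\cap(z+\ran B_i)$. The mean of a bounded random vector in $\R^M$ lies in the convex hull of its values. Hence a finite mixture of these slices gives mass exactly $1/M$ to each cell of $Q_i$.

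We turn each slice $\Sigma$ of this mixture into a plate. Let $P_i$ be the upper block of $B_i$, and fix $z^0=(x^0,y^0)\in\Sigma$. The projection $\Sigma_x$ of $\Sigma$ to $\R^d$ is convex and relatively open in $x^0+\ran P_i$. For a parameter $\zeta\in(0,\eta]$, set
\[
 U_\alpha=\Sigma_x+D_\zeta+b_\alpha,\qquad\pi_\alpha(\xi)=z^0+B_i(\xi-x^0).
\]
Here $D_\zeta$ is the ball of radius $\zeta$ in a subspace of $\ker P_i$ of dimension $k-\operatorname{rank}P_i$. The vectors $b_\alpha\in\ker P_i$, with $|b_\alpha|<\zeta$, are chosen to make the $H_\alpha$ distinct. The map $\pi_\alpha$ sends the uniform distribution on $U_\alpha$ to the uniform distribution on $\Sigma$, and the $x$-component of $\pi_\alpha(\xi)$ is within $2\zeta$ of $\xi$. Give $U_\alpha$ the mass $m_i$ times the weight of $\Sigma$ in the mixture. All the estimates below are uniform in $\zeta$.

Let $S_i$ be the disjoint union of the plates obtained from $Q_i$. For a cell $q\subset Q_i$, the set $A(i,q)=S_i\cap\pi^{-1}(q)$ has mass $m_i/M$. For $i<j$ we introduce two kinds of links:
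\begin{enumerate}
\item[(a)] $\big(A(i,z_i+q),\,A(j,z_j+q),\,c_{ij}/M\big)$, for each cell $q\subset Q$, if $c_{ij}>0$;
\item[(b)] $\big(A(i,q),\,A(j,q),\,1/(\eta M)\big)$, for each cell $q\subset Q_i\cap Q_j$.
\end{enumerate}
Links of the first kind produce the vertical motion. Those of the second kind force a function to depend essentially on $\pi(\xi)$ alone. In both cases the two cells have the same projection to $\R^d$, so each link has length $O(\eta)$, and the total cost is $O(\eta)$. The first two requirements of accuracy hold with an error $C\sigma+O(\eta)$.

\emph{Step 3: the upper bound.}
Take $\phi_\alpha=\varphi\circ\pi_\alpha$, whose full gradient is $B_i^T(\nabla\varphi)\circ\pi_\alpha$. A link of type (b) contributes $O(\eta^2)/(\eta M)$, so these links contribute $O(\eta)$ in total. The other terms are Riemann sums. By \eqref{quad} and \eqref{adm},
\begin{equation}\label{upper}
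 \cJ^+(\phi)\le\fint_Q\cJ'(\varphi(\cdot+w))\,dw+C\sigma+O(\eta)\le\cJ(\varphi)+C\sigma+O(\eta).
\end{equation}

\emph{Step 4: the lower bound.}
Let $u$ be a lower competitor. We may assume that $\cJ^-(u)\le\cJ^-(0)\le\lambda$. Let $u_i(q)$ be its average on $A(i,q)$. Define $v=u_i(q)$ on the cell $q$, where $i$ is the least index with $q\subset Q_i$, and let $v=0$ elsewhere. The links of type (b) give, for every $i$,
\begin{equation}\label{cells}
 \frac1M\sum_{q\subset Q_i}(u_i(q)-v(q))^2\le\lambda\eta.
\end{equation}
Therefore, for each fixed Lipschitz function $g$ on $Q$, and uniformly in $u$,
\begin{equation}\label{transfer}
 \fint_Qv(z_i+w)g(w)\,dw=\fint_{S_i}u\,g(\pi-z_i)\,dm+O(\sqrt\eta).
\end{equation}

On a plate of $S_i$, the function $\rho(\pi-z_i)$ has gradient $B_i^T\nabla\rho(\pi-z_i)\in\ran P_i$, and it has compact support in the factor $\Sigma_x$. By \eqref{transfer} and an integration by parts along $\ran P_i$,
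\[
 B_i^T\nabla\tilde v(z_i)=-\fint_Qv(z_i+w)B_i^T\nabla\rho(w)\,dw
 =\fint_{S_i}\rho(\pi-z_i)\,P_i\nabla u\,dm+O(\sqrt\eta).
\]
Since $\fint_{S_i}\rho(\pi-z_i)\,dm=1+O(\eta)$, formula \eqref{transfer} also gives
\[
 (\tilde v-f)(z_i)=\fint_{S_i}\rho(\pi-z_i)\,(u-f(z_i))\,dm+O(\sqrt\eta).
\]
Finally, by \eqref{cells},
\[
 (\tilde v(z_i)-\tilde v(z_j))^2\le\frac{(1+\sigma)^2}M\sum_{q\subset Q}\big(u_i(z_i+q)-u_j(z_j+q)\big)^2+O(\sqrt\eta).
\]
Apply the Cauchy--Schwarz inequality to the first two formulas, using $\rho\le1+\sigma$ and $|f\circ\pi-f(z_i)|\le C\sigma$ on $S_i$, and add up. With \eqref{quad} we obtain
\[
 W\le\cJ(\tilde v)\le\cJ'(\tilde v)+\sigma\le(1+\sigma)^2\cJ^-(u)+C\sigma+O(\sqrt\eta).
\]
The lemma follows from this and \eqref{upper}, if $\sigma$ and then $\eta$ are small. \qed

\subsection{Proof of Lemma \ref{lem joints}}
Take the network of Lemma \ref{lem links}, and for each test an upper competitor with $\cJ^+(\phi)\le W+2\delta$. After composing with a smooth contraction that fixes $[-1,1]$, we may assume that $|\phi_\alpha|\le2$. We replace each link $(A,A',c)$ by many new plates, which we call connectors. The parameters below are chosen in the order $\varepsilon,r,n$.

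Let $\gamma$ be the product of the normalized restrictions of $m$ to $A$ and $A'$. Almost every pair $(p,q)$, say with $p\in U_\alpha$ and $q\in U_\beta$, satisfies $p\notin H_\beta$ and $q\notin H_\alpha$. Fix a compact set $\Xi$ of such pairs with $\gamma(\Xi)\ge1-\varepsilon$. Since $k\in\{1,d-1\}$, we can choose, for each $\alpha$ and $\beta$, a linear subspace of dimension $k-1$ parallel to both $H_\alpha$ and $H_\beta$. Let $T_r$ be its ball of radius $r$, and define the connector
\[
 \Omega(p,q)=\{p+s(q-p)+v:\ -r<s<1+r,\ v\in T_r\}.
\]
For small $r$, uniformly on $\Xi$, it meets $U_\alpha$ in $p+T_r$ and $U_\beta$ in $q+T_r$.

Sample $n$ independent pairs $(p_i,q_i)$ from $\gamma(\cdot\,|\,\Xi)$. Add the plates $\Omega(p_i,q_i)$, with masses $(1+2r)(c/n)|q_i-p_i|^2$ and with $\pi$ constant, and join each of them to its two original plates. Almost surely all the affine subspaces are distinct. Indeed, $p_i$ lies on no earlier subspace other than $H_\alpha$, and $q_i\notin H_\alpha$. The connectors of all the links lie in $K^{3\delta}$ and have total mass at most $2\delta$.

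For the upper bound, let $\psi$ be the affine function with gradient parallel to $q-p$ such that $\psi(p)=\phi_\alpha(p)$ and $\psi(q)=\phi_\beta(q)$. Let $\chi_p$ be a cutoff equal to $1$ on $B(p,2r)$ and supported in $B(p,3r)$, with gradient $O(1/r)$, and define $\chi_q$ in the same way. On $\Omega(p,q)$ use
\[
 \psi+\chi_p(\phi_\alpha-\psi)+\chi_q(\phi_\beta-\psi).
\]
This function respects the two joints. Its gradient is bounded uniformly in $r$ and in $(p,q)\in\Xi$, and it differs from $\psi$ only on a fraction $O(r)$ of the connector. Its energy is thus $(c/n)\big((\phi_\alpha(p)-\phi_\beta(q))^2+O(r)\big)$. The zero order term on all the connectors is at most $C\delta$, where $C$ depends only on the tests. So $W^+\le W+C\delta$ for small $r$.

For the lower bound, define a bounded linear functional on $\bigoplus_\alpha H^1(U_\alpha)$, the sum being over the original plates, by
\[
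 \ell_{p,q}(u)=\fint_{T_r}\big(u_\alpha(p+v)-u_\beta(q+v)\big)\,dv.
\]
Suppose that $u$ respects the joints. Integration along the segments parallel to $q_i-p_i$ shows that its energy on $\Omega(p_i,q_i)$ is at least $(c/n)\ell_{p_i,q_i}(u)^2$. Hence its energy on the connectors of the link is at least
\begin{equation}\label{wires}
 c\,\Big(\frac1n\sum_i\ell_{p_i,q_i}(u)\Big)^2.
\end{equation}
For fixed $r$, the trace theorem bounds the norms of the $\ell_{p,q}$ uniformly on $\Xi$. By the law of large numbers in Hilbert space, $\frac1n\sum_i\ell_{p_i,q_i}$ converges in norm to its mean $\ell$. Translations are continuous in $L^1$, so the laws of $p+v$ and $q+v$ are close in total variation to the marginals of $\gamma$. Therefore
\[
 \Big|\ell(u)-\Big(\fint_Au\,dm-\fint_{A'}u\,dm\Big)\Big|\le4\varepsilon+o(1)\qquad\text{as }r\to0,
\]
uniformly for $|u|\le1$. We need only consider competitors with $\cJ_S(u)\le\cJ_S(0)$, and these are bounded in $\bigoplus_\alpha H^1(U_\alpha)$. For them, \eqref{wires} is uniformly close to the term of the link in $\cJ^-$. Thus $W^-\ge W-2\delta$ for suitable parameters and a suitable sample. Since $\delta$ is arbitrary, the lemma follows. \qed

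\subsection{Proof of Lemma \ref{lem plane}}
Carry out the two preceding constructions. Add segments of very small mass, on new lines, to make the union connected, and declare every pair of plates to be a joint. This can only increase $W^-$, so it remains to bound $W^+$.

Since $N=d=2$, the function $\varphi$ is defined on the plane, and each slice is a segment or a point. Fix $\sigma$ and $\eta$, and take $\zeta$ small. There is a $2$-Lipschitz map $\chi$ of the plane that collapses the disk of radius $2\zeta$ about each point slice to its center, and that is the identity outside the disks of radius $4\zeta$. Consider the restriction of $\varphi\circ\chi$ to the plates.

It is constant on the plates that come from points. On the plates that come from segments, it differs from $\varphi$ only on a set of mass $O(\zeta)$. Hence, as $\zeta\to0$, its contribution to $\cJ_S$ on the original plates has the same limit as that of $(\varphi\circ\pi_\alpha)$. The remaining plates have total mass $O(\eta)$, and $\varphi\circ\chi$ and its gradient are bounded independently of all the parameters. By \eqref{upper},
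\[
 \cJ_S(\varphi\circ\chi)\le\cJ(\varphi)+C\sigma+O(\eta)
\]
for small $\zeta$, where the derivatives are taken along the plates.

On each plate, approximate this function in $H^1$ by a smooth function that is constant, with the same value, near each of the finitely many intersection points. Extend it as a constant in the normal direction. The result is an upper competitor that respects all the joints. \qed

\subsection{Proof of Lemma \ref{lem thick}}
Let $U_{\alpha,\epsilon}$ be the open slab of thickness $\epsilon\theta_\alpha$ whose middle section is $U_\alpha$. Let $L$ be the union of the sets $H_\alpha\cap H_\beta$, $\alpha\ne\beta$, each of which is empty or has dimension $d-2$. For small $\epsilon$, all overlaps of the slabs lie in the closed $C\epsilon$-neighborhood $L_\epsilon$ of $L$.

Suppose that $d\ge3$. Then there is a linear function $\ell$ on $\R^d$ that is nonconstant on each nonempty $H_\alpha\cap H_\beta$. Call the singletons $\{\alpha\}$ and the joints $\{\alpha,\beta\}$ \emph{colors}. For $\kappa>0$, assign the colors cyclically to the open layers $\{i\kappa<\ell<(i+1)\kappa\}$, $i\in\mathbb Z$. Let $O_\alpha$ be the union of the layers whose color contains $\alpha$. If every pair is a joint, put instead $O_\alpha=\R^d$. Define
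\[
 G_\alpha=U_{\alpha,\epsilon}\cap\big(O_\alpha\cup(\R^d\setminus L_\epsilon)\big),\qquad G=\bigcup_\alpha G_\alpha,\qquad m=\epsilon^{-1}dx.
\]
In words, the slabs take turns in passing through each crossing. At a point of $G$, let $\pi=\pi_\alpha$, where $\alpha$ is the least index for which $G_\alpha$ contains the point. We have $|G|=O(\epsilon)$ and $|U_{\alpha,\epsilon}\cap L_\epsilon|=O(\epsilon^2)$. So the first two requirements of $2\delta$-accuracy hold for small $\epsilon$.

\emph{The upper bound.}
The open sets $G_\alpha$ and $G_\beta$ meet only if $\{\alpha,\beta\}$ is a joint. In that case their intersection lies in any given neighborhood of $\overline U_\alpha\cap\overline U_\beta$, once $\epsilon$ is small. Hence an upper competitor that respects the joints defines a smooth function on $G$, and $\limsup_{\epsilon\to0}W(G)\le W^+$.

\emph{The lower bound as $\epsilon\to0$.}
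Let $u_\epsilon$ minimize $\cJ_G$. Then $|u_\epsilon|\le1$ and $\int_G|\nabla u_\epsilon|^2dx=O(\epsilon)$. Let $u_{\alpha,\epsilon}$ be its average across the slab $U_{\alpha,\epsilon}$. For small $\epsilon$, this average is defined and bounded in $H^1$ on any relatively compact open subset of $U_\alpha\cap(O_\alpha\cup(\R^d\setminus L))$. Take a sequence of $\epsilon$ that realizes the lower limit of $W(G)$, and pass to weak limits $u^\kappa_\alpha$. The slabs over compact subsets of the sets $U_\alpha\setminus L$ are eventually disjoint. By Jensen's inequality and lower semicontinuity,
\begin{equation}\label{liminf}
 \sum_\alpha\int_{U_\alpha\setminus L}\big(|\nabla u^\kappa_\alpha|^2+\lambda(u^\kappa_\alpha-f\circ\pi)^2\big)\,dm\le\liminf_{\epsilon\to0}W(G).
\end{equation}
By construction, $u_\alpha^\kappa$ has no jump across $L\cap O_\alpha$.

We claim that, at a joint, the traces of $u^\kappa_\alpha$ and $u^\kappa_\beta$ agree on $U_\alpha\cap U_\beta\cap O_\alpha\cap O_\beta$. Let $\omega$ be a compact subset of this set. In the two dimensional plane normal to $H_\alpha\cap H_\beta$ at a point of $\omega$, the two slabs are crossing strips. Take in each strip the rectangle of length $\epsilon$ centered at that point. For small $\epsilon$ both rectangles lie in $G$, and they contain a common disk of radius comparable to $\epsilon$. The trace and Poincar\'e inequalities compare the average over the middle cross section of either rectangle with the average over the disk. In two dimensions the constant does not depend on the scale. Integrating over $\omega$, we get
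\[
 \int_\omega|u_{\alpha,\epsilon}-u_{\beta,\epsilon}|^2\le C\int_G|\nabla u_\epsilon|^2dx=O(\epsilon),
\]
which proves the claim. If every pair is a joint, \eqref{liminf} now gives $W^-\le\liminf W(G)$, and we are done.

\emph{The lower bound as $\kappa\to0$.}
Each $U_\alpha\setminus L$ is a finite union of convex open sets that do not depend on $\kappa$. Along a sequence $\kappa\to0$, the functions $u^\kappa_\alpha$ converge weakly in $H^1$ on each of these sets, and so their traces converge strongly in $L^2$. Let $j^\kappa$ be either the jump of $u_\alpha^\kappa$ across a facet, or the difference of one sided traces of $u^\kappa_\alpha$ and $u^\kappa_\beta$ at a joint. Let $j$ be its limit.

In both cases $j^\kappa$ vanishes on the layers of one color. On $H_\alpha\cap H_\beta$, the indicator function of these layers converges weakly to a positive constant. Since $j^\kappa\to j$ strongly, it follows that $j=0$. Thus the limit of $(u_\alpha^\kappa)$ is a lower competitor that respects the joints. By \eqref{liminf},
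\[
 W^-\le\liminf_{\kappa\to0}\,\liminf_{\epsilon\to0}W(G).
\]
It remains to choose $\kappa$ and then $\epsilon$ small. \qed

\section{Convergence of diffusion processes}\label{sec conv}
Let $Y$ be a reversible Markov process and let $F\in\cF^d$ take values in $K$. Given $\phi_1,\dots,\phi_{N-d}\in\cF$ with values in $[-1,1]$, put $\Psi=(F,\phi_1,\dots,\phi_{N-d})$. We say that $(Y,F)$ is \emph{$k$-admissible} if, for every such $\Psi$, the law of $\Psi(Y_0)$ and the form $u\mapsto\cE(u\circ\Psi)$ are a $k$-admissible pair. We first derive this property from (Q$_k$), and then show that it is enough for convergence.

\begin{Lemma}\label{lem adm}
If a continuous process in $K$ satisfies \emph{(R)} and \emph{(Q$_k$)}, then $(Y,F)$ is $k$-admissible.
\end{Lemma}
\begin{proof}
The sums that define $\langle X\rangle_1$ converge in $L^1$. So $n\E|X_{1/n}-X_0|^2$ is bounded, and $F\in\cF^d$. Fix $\Psi$, and let $\mu$ now denote the law of $\Psi(Y_0)$. Write $z=\Psi(Y_0)$ and $\Psi(Y_h)=z+s\omega$, with $s\ge0$ and $|\omega|=1$. Let $\nu_h$ be the image of the measure $(s^2/2h)\,d\mathbb P$ under $(z,s,\omega)$. These measures have bounded masses and live on a compact set. Let $\nu_0$ be a limit along a subsequence of $h=1/n$. Then
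\[
 \cE(u\circ\Psi)=\int(\nabla_{s,\omega}u(z))^2\,d\nu_0.
\]

Let $\omega_x$ be the $x$-component of $\omega$, and put $\Delta_i=X_{(i+1)/n}-X_{i/n}$. For $\varepsilon>0$,
\[
 \int_{\{s|\omega_x|>\varepsilon\}}|\omega_x|^2\,d\nu_{1/n}=\frac12\,\E\sum_{i<n}|\Delta_i|^2\mathbf 1_{\{|\Delta_i|>\varepsilon\}}\longrightarrow0,
\]
by the continuity of the paths and uniform integrability. Hence $\omega$ is vertical $\nu_0$-almost everywhere on $\{s>0\}$, and this part of $\nu_0$ can be put into the measure $\nu$ of \eqref{adm}.

The part with $s=0$ contributes $\int\nabla u\cdot A(dz)\nabla u$, where $A(dz)=\int_{\{s=0\}}\omega\otimes\omega\,d\nu_0$. By Lemma \ref{lem qv} and (Q$_k$), for continuous $g\ge0$,
\[
 \int g(z)\,\omega_x\otimes\omega_x\,d\nu_0=\lim\frac1{2h}\E\big[g(\Psi(Y_0))\langle F(Y)\rangle_h\big]\in\Big(\int g\,d\mu\Big)\cA_k.
\]
So the upper left $d\times d$ block of $A$ is $a(z)\mu(dz)$, with $a(z)\in\cA_k$. Write the density of $A$ with respect to $\mu+\tr A$ in blocks $A_{xx},A_{xy},A_{yx},A_{yy}$. Let $A_{xx}^+$ be the pseudoinverse, and set $\Theta=\binom{\Id}{A_{yx}A_{xx}^+}$. The measure $A-\Theta a\Theta^T\mu$ has only a lower right block, whose density is the Schur complement $A_{yy}-A_{yx}A_{xx}^+A_{xy}\ge0$. After diagonalization it too can be put into $\nu$.

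Finally, write $a=\sum_it_iP_i$ as a convex combination of projections of rank at most $k$. Then $\Theta a\Theta^T=\sum_it_iB_iB_i^T$ with $B_i=\Theta P_i\in\mathcal B_k$. Take $\Lambda=\mu(dz)\sum_it_i(z)\delta_{B_i(z)}$. The integral of $|B|^2$ is at most the mass of $\nu_0$.
\end{proof}

\begin{Lemma}\label{lem real}
Let $d\ge3$. If $(Y,F)$ is $(d-1)$-admissible, then $F(Y)$ has the finite dimensional distributions of a thin domain limit on $K$. If it is $1$-admissible, the same is true with a graph limit.
\end{Lemma}
\begin{proof}
Choose $\phi_1,\phi_2,\ldots\in\cF$, bounded by $1$, whose span is dense in $\cF$. They generate the $\sigma$-field up to null sets. Replacing $Y$ by its image under $(F,\phi_1,\phi_2,\dots)$, we may therefore assume that $E=\overline{K^1}\times[-2,2]^{\mathbb N}$ and that $F$ is the first projection. Smooth functions of finitely many coordinates are dense in $\cF$ and in $C(E)$. Choose a sequence of such functions, bounded by $1$, that is dense in the unit ball of $C(E)$, and list its pairs with the rational numbers $\lambda>0$.

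Given $n$, take the first $n$ pairs as tests. Choose $N\ge n$ so large that they depend only on the first $N$ coordinates, and that the infima \eqref{W} are attained up to $1/n$ by smooth functions of these coordinates. Proposition \ref{prop constr} gives a $1/n$-accurate domain or graph. Let $X^n$ be the stationary Brownian motion on it, and let $\pi_n$ be the map $\pi$, completed by zeros.

The total mass of the model tends to $1$, and normalizing $m$ divides $W(S)$ by this mass. Thus Lemma \ref{lem crit} applies, and the finite dimensional distributions of $\pi_n(X^n)$ converge to those of $Y$. By the second requirement of accuracy and by stationarity, $X^n_t-F(\pi_n(X^n_t))\to0$ in probability for each $t$. Tightness follows from \eqref{fourth}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{prop compress}, a thin domain limit is a limit of $(\mu_n,a_n)$-diffusions with $a_n\in\cA_{d-1}$. Proposition \ref{prop closed} gives (R) and (Q$_{d-1}$). This half of the proof is also valid for $d=2$. The converse follows from Lemmas \ref{lem adm} and \ref{lem real}.
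\end{proof}

\begin{proof}[Proof of Theorem \ref{diff thm}]
If the diffusion is a thin domain limit, it satisfies (Q$_{d-1}$). Dividing \eqref{qv diff} by $2t$ and letting $t\to0$, we get $a(X_0)\in\cA_{d-1}$. Conversely, if $a\in\cA_{d-1}$, the decomposition of $a$ into projections gives \eqref{adm} with $N=d$ and $\nu=0$. Smooth functions are dense in $\cF$ by definition. We conclude from Proposition \ref{prop constr} and Lemma \ref{lem crit}, as in Lemma \ref{lem real}. For $d=2$ this argument shows that the diffusion is also a graph limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{graph thm}]
A Brownian motion on a weighted graph has $a\in\cA_1$. So (i) follows from Proposition \ref{prop closed} and Lemmas \ref{lem adm} and \ref{lem real}.

Let $d=2$. A limit of either kind is a limit of $(\mu_n,a_n)$-diffusions with $a_n\in\cA_1$, supported in $\overline{K^{\delta_n}}$ for some $\delta_n\to0$. By the preceding proof, each of these diffusions is both a thin domain limit and a graph limit on $\overline{K^{\delta_n}}$. A diagonal argument shows that the two classes coincide. They satisfy (R) and (Q$_1$) by Proposition \ref{prop closed}.

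For the last assertion, let $K$ be the union of $[-1,1]\times\{0\}$ and $\{0\}\times[-1,1]$. Let $X$ choose one of the two segments by a fair coin toss and perform a stationary reflected Brownian motion on it. Then (R) and (Q$_1$) hold. Suppose that $Z^n=Z^{G_n}$ converges weakly to $X$.

For $\delta<1/2$, put $f(x)=\min(1,|x_1|/\delta)$ and $u_n=P_1^nf\in C^\infty(\overline{G_n})$. By the spectral theorem, $\cE_n(u_n)$ and $\|u_n-f\|^2$ are both at most $\frac12\E(f(Z^n_1)-f(Z_0^n))^2$, and the limit of this quantity is at most $\delta$. By \eqref{LZ} and Doob's inequality,
\begin{equation}\label{cross}
 \limsup_n\ \E\sup_{t\le1}|u_n(Z^n_t)-f(Z^n_0)|^2\le C\delta.
\end{equation}
Consider two open sets of paths on $[0,1]$. In the first, the path goes from $\{x_1<-1/2\}$ to $\{x_1>1/2\}$ within $\{|x_2|<1/2\}$. In the second, it goes from $\{x_2<-1/2\}$ to $\{x_2>1/2\}$ within $\{|x_1|<\delta/4\}$. For $X$, both have a positive probability that does not depend on $\delta$. At the starting point, $f=1$ in the first case and $f<1/4$ in the second. By \eqref{cross}, for small $\delta$ and large $n$, the set $\overline{G_n}$ contains a path of the first kind on which $u_n>1/2$, and one of the second kind on which $u_n<1/2$. In the plane two such paths must meet, which is a contradiction.
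\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(i) Reversibility is necessary by (R). Suppose that the diffusion is reversible. Integration by parts shows that its stationary law $\mu$ has a smooth positive density on each edge, together with atoms at the vertices with $\alpha_j>0$. Its Dirichlet form is $\sum_l\int a_l|u'|^2d\mu$ on $H^1(\Gamma)$, the integrals being over the open edges. The smooth functions that are constant near the vertices are dense in $H^1(\Gamma)$. So this is a $(\mu,a)$-diffusion, where $a$ vanishes at the vertices and equals $a_l$ times the tangential projection on $I_l$. Apply Theorem \ref{diff thm}.

(ii) Adjoin to $\Gamma$ the states $(O_j,r)$, $r>0$. Let $F$ be the identity on $\Gamma$, and let $F(O_j,r)=O_j$. Up to a common normalizing factor, take
\begin{align*}
 \mu&=\sum_ls_l\,dx|_{I_l}+\sum_jw_j\big(\alpha_j\delta_{O_j}+r^{-1}\varkappa_j(dr)\big),\\
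 \cE(u)&=\sum_ls_l\int_{I_l}|u'|^2dx+\sum_jw_j\int(u(O_j,r)-u(O_j))^2\varkappa_j(dr),
\end{align*}
where $u|_\Gamma\in H^1(\Gamma)$. This form is closed, densely defined and Markovian, and it vanishes on constants. So it defines a reversible Markov process $Y$. The pair $(Y,F)$ is $1$-admissible, hence $(d-1)$-admissible. Indeed, the jumps are vertical, and we can take $B=\Psi'\otimes e_l$ on the open edge with direction $e_l$, and $B=0$ elsewhere. Lemma \ref{lem real} gives the process $X$.

The resolvent $u$ of $Y$, applied to $f\circ F$, satisfies $\lambda u-u''=f$ on the edges, and
\begin{align*}
 \lambda u(O_j,r)+r\big(u(O_j,r)-u(O_j)\big)&=f(O_j),\\
 \alpha_j(\lambda u-f)(O_j)+\int\big(u(O_j)-u(O_j,r)\big)\varkappa_j(dr)&=\sum_lp_{j,l}\,\partial_lu(O_j).
\end{align*}
The first equation gives $u(O_j)-u(O_j,r)=u''(O_j)/(\lambda+r)$, and the second then becomes \eqref{memory}.
\end{proof}

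\section{Remarks}\label{sec rem}
Some restriction on the initial law is needed for the classification to have any content. If $d\ge3$, $K$ is a ball and the initial laws in \eqref{rbm} are arbitrary, then \emph{every} continuous process in $K$ is a limit. To prove this, it suffices to approximate a finite mixture of smooth paths $\gamma_i$ that are constant after some time $T$. Take $Y=(i,S)$, where the index $i$ does not change and $S$ is the reflected diffusion on $[0,T]$ with generator $\varepsilon\partial^2+\partial$, and let $F=\gamma_i(S)$. For small $\varepsilon$, Theorem \ref{main} applies. Its proof gives the joint convergence of $(\pi_n(Z^{G_n}_0),Z^{G_n})$. We may therefore reweight the initial law by any continuous function of $\pi_n$ and, by approximation, start $Y$ from any law that has a density with respect to $\mu$. Start $S$ in $[0,\varepsilon]$ and let $\varepsilon\to0$.

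Our theorems describe the set of all limits. Finding the limit of a given family, uniformly in the starting point, is a different problem, and Theorem \ref{main} does not replace results such as those of \cite{FW,Hsu}. In particular, the absorbing vertices of \cite{Hsu} carry all the mass in equilibrium, so they appear here as constant processes.

Two questions remain open. In the plane, Theorem \ref{graph thm} reduces the problem to planar graphs, but we have no intrinsic condition that describes the obstruction for a general process. In any dimension, we have not treated domains whose volume stays bounded away from zero. The trace inequality then fails, and one has to determine which effective conductivities several interpenetrating phases can have at the same time.

\appendix
\section{Proof of Lemma \ref{lem qv}}
If $u$ is in the domain of the generator $L$, then $M^u_t=u(Y_t)-u(Y_0)-\int_0^tLu(Y_s)\,ds$ is a martingale with $\E(M_t^u)^2=2t\cE(u)$. The integral is taken in $L^2(\mathbb P)$. By continuity, $u\mapsto M^u$ extends to $\cF$. The relation
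\begin{equation}\label{zero energy}
 \E\big(u(Y_h)-u(Y_0)-M_h^u\big)^2=o(h)
\end{equation}
is clear on the domain of $L$. It extends to $\cF$, because its left side is at most $8h\cE(u)$.

Let $M$ be a right continuous version of $M^F$. By Dol\'eans' theorem \cite{Do}, the sums of squared increments of a square integrable martingale converge in $L^1$ to $[M]_t$ as the mesh tends to zero. By \eqref{zero energy}, stationarity and the Cauchy--Schwarz inequality, the sums for $X$ have the same limit. Thus $\langle X\rangle_t=[M]_t$. Finally, $\E[M_h^{\otimes2}-[M]_h\,|\,Y_0]=0$, while $\E|(X_h-X_0)^{\otimes2}-M_h^{\otimes2}|=o(h)$ by \eqref{zero energy}. \qed

\section{Proof of Lemma \ref{lem crit}}
Write $f_n=f\circ\pi_n$. The minimizer in \eqref{W} is $\lambda$ times the resolvent of $f$, so
\[
 W(f,\lambda)=\lambda\|f\|^2-\lambda^2\int_0^\infty e^{-\lambda t}\langle f,P_tf\rangle\,dt.
\]
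The functions $t\mapsto\langle f_n,P^n_tf_n\rangle$ are uniformly bounded and nonincreasing. By Helly's theorem and the uniqueness of Laplace transforms, they converge to the continuous function $\langle f,P_tf\rangle$. By density and polarization, $\langle g_n,P_t^nf_n\rangle\to\langle g,P_tf\rangle$ for all $f,g\in C(E)$. Expanding the square, we get
\begin{equation}\label{strong}
 \|P^n_tf_n-g_n\|\longrightarrow\|P_tf-g\|.
\end{equation}

Say that $h^n\in L^2(\mu_n)$ converges to $h\in L^2(\mu)$ if, for every $\varepsilon>0$, there is $g\in C(E)$ with $\|h-g\|<\varepsilon$ and $\limsup\|h^n-g_n\|<\varepsilon$. This implies that the integrals converge. It is preserved under multiplication by continuous functions and, by \eqref{strong}, under the semigroups. Hence the integrals of $f^0_nP^n_{t_1}(f^1_nP^n_{t_2}(\cdots))$ converge, for all $f^0,f^1,\ldots\in C(E)$. \qed

\end{document}
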